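\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\newcommand{\om}{\omega}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\epsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\thick}{\mathrm{thick}}
\newcommand{\thin}{\mathrm{thin}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\title[Compactness, algebraic limits and collapsing]{Compactness of constant scalar curvature K\"ahler cone metrics, algebraic limits and collapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

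\begin{document}

\begin{abstract}
We prove a thick-thin compactness theorem for constant scalar curvature K\"ahler (cscK) metrics, with or without cone singularities, in every dimension. Any sequence of such metrics on projective manifolds of bounded degree has a subsequence which splits into two parts. One part converges smoothly to an at most countable union of quasi-projective cscK manifolds, and the other part collapses. No bound is assumed on the entropy, the Ricci curvature, the diameter or the Sobolev constant. The complex structure may degenerate and the cone angles may tend to zero.

As a first application, we show that a definite amount of volume always converges when the canonical bundle is ample, whatever the polarization. As a second application, we obtain a concentration-compactness alternative at the endpoint of the path of cscK cone metrics on an arbitrary compact K\"ahler manifold.
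\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The existence problem for constant scalar curvature K\"ahler (cscK) metrics has a variational answer. Chen--Cheng \cite{CC1,CC2} deduced existence from properness of the $K$-energy, and Zheng \cite{Zh} extended their theorem to metrics with cone singularities. Algebraic forms of this criterion are given in \cite{BJ,DZ,Tr}, and singular varieties are treated in \cite{PT,Liu}. Properness is used to bound the entropy, and the entropy bound prevents the metrics from degenerating. This bound is lost at the end of a continuity path and at the boundary of a moduli space. For instance, it is shown in \cite{Zh} that varying the cone angle gives an open path, but the limit at its endpoint is not described.

For Riemann surfaces, a degenerating sequence of constant curvature metrics either collapses or breaks into punctured algebraic curves. Donaldson \cite{Do} proposed a similar picture for unstable toric surfaces, with some pieces carrying canonical metrics and others collapsing; see also \cite{Sz}. The aim of this article is to prove a decomposition of this kind for arbitrary sequences of cscK metrics in bounded projective families.

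Earlier compactness theorems need further hypotheses. The results of Anderson, Tian--Viaclovsky and Chen--Weber \cite{An,TV,CW} require non-collapsing and a scale invariant integral bound on the curvature. Zhang--Zhou \cite{ZZ} study non-collapsed polarized cscK surfaces, and Fong--Liu \cite{FL} study classes near the canonical class. The algebraicity theorems of Donaldson--Sun \cite{DS} and Liu--Sz\'ekelyhidi \cite{LS} require non-collapsing and a lower Ricci bound. The closest model for our result is the theorem of Song--Sturm--Wang \cite{SSW} on K\"ahler--Einstein metrics of negative scalar curvature.

\bigskip

We need two definitions. Throughout, $X$ is a connected compact K\"ahler manifold of dimension $n\geq2$, and $D$ is a simple normal crossing divisor, possibly empty. Cone angles lie in $(0,2\pi]$. We identify line bundles with their Chern classes, and write $\alpha\prec\alpha'$ when $\alpha'-\alpha$ is a K\"ahler class.

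\begin{defn}\label{bounded}
Let $\Lambda\geq1$. A K\"ahler cone metric $(X,D,\om)$ is \emph{$\Lambda$-bounded} if $|S(\om)|\leq\Lambda$ on $X\setminus D$ and there is a very ample line bundle $H$ with
\[
H^n\leq\Lambda,\quad D\cdot H^{n-1}\leq\Lambda,\quad
\Lambda^{-1}H\prec[\om]\prec\Lambda H,\quad \pm K_X\prec\Lambda H .
\]
A sequence $(X_j,D_j,\om_j)$ is \emph{bounded} if all its terms are $\Lambda$-bounded for one $\Lambda$. Finite morphisms $\Phi_j:X_j\to\PP^n$ are called \emph{bounded projections} if $\Phi_j^*\mathcal O(1)\prec\Gamma H_j$ for some $\Gamma$ independent of $j$.
\end{defn}

For cscK metrics these conditions are cohomological. By Matsusaka's theorem \cite{Ma}, they hold for any sequence of polarized cscK manifolds with a fixed Hilbert polynomial.

\begin{defn}\label{component}
A \emph{limit component} $(U,\om_U,\iota_j)$ of a bounded sequence consists of
\begin{itemize}
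\item a connected finite \'etale cover $\pi:U\to\PP^n\setminus\{P=0\}$ of the complement of a hypersurface, with a cscK metric $\om_U$ on $U$;
\item holomorphic open embeddings $\iota_j$ of open subsets of $U$ into $X_j\setminus D_j$, such that $\iota_j$ is defined on any given compact set for large $j$.
\end{itemize}
We require that $\iota_j^*\om_j\to\om_U$ in $C^\infty_{loc}(U)$ and that $\Phi_j\circ\iota_j=\pi$ for some bounded projections $\Phi_j$.
\end{defn}

In particular, $U$ is a smooth quasi-projective variety.

\begin{thm}[Compactness theorem]\label{main}
Let $(X_j,D_j,\om_j)$ be a bounded sequence of cscK cone metrics. After passing to a subsequence, there are an at most countable, possibly empty, family of limit components $(U_a,\om_{U_a},\iota^a_j)$ and decompositions $X_j=X_j^{\thick}\sqcup X_j^{\thin}$ with the following properties.
\begin{enumerate}[\rm(1)]
\item \emph{The thick part converges.} It is a finite disjoint union of sets $\iota_j^a(K_{a,j})$, where for each $a$ the compact sets $K_{a,j}$ exhaust $U_a$. Moreover,
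\[
\Vol_{\om_j}(X_j^{\thick})\longrightarrow\sum_a\Vol(U_a).
\]
\item \emph{The thin part collapses.} For every $\eps>0$ there are smooth K\"ahler metrics $\om_j'$ on $X_j$ and measurable sets $E_j\subset X_j$ such that
\[
\Ric(\om'_j)\geq-C(\eps)\om'_j,\quad
\int_{X_j}|\om_j'-\om_j|_{\om_j}\om_j^n\leq\eps,\quad
\limsup_j\Vol_{\om_j}(E_j)\leq\eps,
\]
and
\[
\sup_{x\in X_j^{\thin}\setminus E_j}\Vol_{\om_j'}B_{\om'_j}(x,1)\longrightarrow0 .
\]
\item \emph{The thin part supports no Sobolev inequality.} Let $\Omega_j\subset X_j\setminus D_j$ be open sets. Suppose that for some fixed $q>1$ and $C$, all Lipschitz functions $f$ on $X_j$ satisfy
\begin{equation}\label{sobolev}
\Big(\int_{\Omega_j}|f|^{2q}\om_j^n\Big)^{1/q}\leq C\int_{\Omega_j}(|df|_{\om_j}^2+f^2)\,\om_j^n .
\end{equation}
Then $\Vol_{\om_j}(\Omega_j\cap X_j^{\thin})\to0$.
\end{enumerate}
\end{thm}

By (3), a single sequence of balls of fixed radius and bounded geometry forces smooth convergence on a whole quasi-projective manifold. To my knowledge the theorem is new even when $D_j=\emptyset$.

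\begin{rem}
Neither part can be omitted. A collapsing sequence of flat polarized abelian varieties has no limit component. The product of a fixed curve with hyperbolic curves acquiring a separating node has two. The metrics $\om_{U_a}$ need not be complete, since a hypersurface has been removed, and we make no claim about their metric completions.
\end{rem}

When the canonical bundle is ample, the thick part is never empty.

\begin{thm}[Non-collapsing theorem]\label{ample}
In Theorem \ref{main}, assume that every $K_{X_j}$ is ample. Then the K\"ahler--Einstein volume of $X_j^{\thin}$ tends to zero, and
\[
\sum_a\Vol(U_a)\geq\limsup_j\Big(\frac{n}{|S(\om_j)|}\Big)^nK_{X_j}^n>0 .
\]
\end{thm}

The number of components is controlled by the eigenvalues $0=\lambda_0\leq\lambda_1\leq\cdots$ of the Laplacian.

\begin{cor}\label{eigen}
In Theorem \ref{main}, assume that $\inf_j\lambda_k(\om_j)>0$. Then there are at most $k$ limit components. If there are exactly $k$, then $\Vol_{\om_j}(X_j^{\thin})\to0$. In particular, if $K_{X_j}$ is ample and $\inf_j\lambda_1(\om_j)>0$, a subsequence converges to one quasi-projective cscK manifold without loss of volume.
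\end{cor}

\bigskip

We now describe the proof and the organization of the paper. After the preliminaries in Section \ref{prelim}, we approximate $\om_j$ in Section \ref{approx} by a smooth metric $\om_j'$ whose Ricci curvature is bounded below and whose volume form is dominated by $\om_j^n$. Wherever $\om'_j$ does not collapse, a holomorphic chart from \cite{LS} and H\"ormander's estimate produce bounded projections which are non-degenerate on a small ball. In Section \ref{construction} we show that non-degeneracy on any set of definite volume spreads to smooth convergence on a Zariski open set. In Section \ref{decomposition} we choose a maximal disjoint family of limit components and prove the three results above.

The spreading rests on the a priori estimates of Section \ref{estimates}. With respect to a reference metric $\chi$, the cscK equation is the system
\begin{equation}\label{system}
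\om^n=e^F\chi^n,\qquad \Delta_\om F=\tr_\om\Ric(\chi)-S(\om).
\end{equation}
Given a set $B$ of definite $\om$-volume, we solve a Monge--Amp\`ere equation which moves the volume of $B$ to its complement. The solution is strictly $\om$-subharmonic outside $B$. It yields an $\om$-plurisubharmonic barrier $b\leq0$, with $\max_Bb\geq-1$, such that
\begin{equation}\label{harnack}
\min_BF+Ab\leq F\leq\max_BF-Ab .
\end{equation}
This inequality takes the place of the entropy bound. Using $b$ as a weight, we then obtain $W^{2,p}$-estimates, which degenerate only along an analytic set.

Auxiliary Monge--Amp\`ere equations were introduced into this subject by Chen--Cheng \cite{CC1} and developed by Guo--Phong--Tong \cite{GPT}. Our second order estimate follows the integral method of \cite{CH,CC1}. Singular weights were inserted into that method, following Tsuji's trick, in \cite{Zh,PT}. The new point is that the barrier is built from the set $B$, so that nothing has to be known about the rest of the manifold.

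\bigskip

In Section \ref{path} we apply the estimates on a fixed manifold, which need not be projective. The result is an analogue of the Brezis--Merle alternative \cite{BM}.

\begin{thm}[Endpoint theorem]\label{endpoint}
Fix $(X,D)$. Let $\theta_j\to\theta$ be a smoothly convergent sequence of closed real $(1,1)$-forms, with $[\theta]$ big. Let $\om_j=\theta_j+dd^c\vphi_j$, $\sup_X\vphi_j=0$, be cscK cone metrics with arbitrary cone angles along $D$ and bounded scalar curvatures. Then one of the following holds.
\begin{enumerate}[\rm(i)]
\item For every $C$, we have $\Vol_{\om_j}\{\vphi_j\geq-C\}\to0$.
\item A subsequence of $\vphi_j$ converges in $C^\infty_{loc}$, outside a proper analytic subset of $X$, to the potential of a cscK metric.
\end{enumerate}
\end{thm}

With $\theta_j=\theta$, this applies to both ends of the cscK cone path of \cite{Zh}. With $D=\emptyset$, it applies to the singular cscK metrics in big classes which are defined in \cite{Zh} as $L^1$-limits of cscK potentials. Their regularity is asked about there. They are smooth on a Zariski open set unless all the volume escapes as in (i).

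We leave the finer structure of the decomposition open.

\begin{ques}
Can infinitely many limit components occur? If the volume of the thin part is bounded below, must $\lambda_k(\om_j)$ tend to zero for every $k$?
\end{ques}

\section{Constant scalar curvature K\"ahler cone metrics}\label{prelim}

\subsection{Conventions}
We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and
\begin{gather*}
\Ric(\om)=-dd^c\log\om^n,\qquad S(\om)=\tr_\om\Ric(\om),\qquad \Vol_\om(E)=\int_E\om^n,\\
\Delta_\om f=\tr_\om dd^cf,\qquad |df|^2_\om=\tr_\om(df\wedge d^cf).
\end{gather*}
Let $s_D$ be a defining section of $D$, with a smooth Hermitian norm such that $|s_D|\leq1$. Lebesgue measure in a chart is written $dV$.

A \emph{K\"ahler cone metric} is a closed positive $(1,1)$-current $\om$ with continuous local potentials, which is a smooth K\"ahler metric on $X\setminus D$ and is locally quasi-isometric to the flat cone model along $D$. It is \emph{cscK} if $S(\om)$ is constant on $X\setminus D$. This includes the metrics of \cite{Zh}. If $\om_0$ is a smooth K\"ahler form, then
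\begin{equation}\label{cone}
\om\geq c_\om\om_0,\qquad \om^n\leq C_\om|s_D|^{-2}\om_0^n,\qquad \om^n/\om_0^n\in L^{r}\ \text{ for some }r>1 .
\end{equation}
We use nothing else about the behaviour of $\om$ near $D$. The constants in \eqref{cone} depend on $\om$ and never enter a uniform estimate. Eigenvalues are defined by the min-max principle on $C^\infty(X)$.

\subsection{Cutoff functions}
Fix a smooth $\zeta:\mathbb R\to[0,1]$ which vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$.

\begin{lem}\label{cutoff}
Let $\rho$ be a smooth function with compact superlevel sets on a complex manifold. Assume that $dd^c\rho\geq-\theta$ for a smooth form $\theta\geq0$. Let $L>0$, and let $\om'$ be K\"ahler near $\{\rho\geq-3L\}$. Then $\eta_L=\zeta(\rho/L)$ satisfies
\[
\int|d\eta_L|^2_{\om'}\,\om'^n\leq\frac{C_n}{L}\int_{\{\rho\geq-3L\}}\theta\wedge\om'^{n-1}.
\]
\end{lem}

\begin{proof}
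Choose a smooth convex function $\gamma$, constant on $(-\infty,-3L]$, with $0\leq\gamma'\leq1$ and with $\gamma''\geq\frac1{2L}$ on $[-2L,-L]$. Stokes' theorem gives $\int dd^c\gamma(\rho)\wedge\om'^{n-1}=0$. Therefore
\[
\int\gamma''(\rho)\,d\rho\wedge d^c\rho\wedge\om'^{n-1}\leq\int\gamma'(\rho)\,\theta\wedge\om'^{n-1}.
\]
Since $|d\eta_L|^2\leq CL^{-1}\gamma''(\rho)|d\rho|^2$, the lemma follows.
\end{proof}

Let $U$ be a limit component, and take $\rho=\pi^*\log|P|^2$, using the Fubini--Study norm. We transplant $\eta_L$ to $X_j$ by $\iota_j$ and extend it by zero. Let $\om'_j$ be either $\om_j$ or a smooth K\"ahler metric with $[\om'_j]\prec\Gamma H_j$. The numbers $\Phi_j^*\mathcal O(1)\cdot[\om_j']^{n-1}$ are bounded, so
\begin{equation}\label{capacity}
\limsup_{j\to\infty}\int_{X_j}|d\eta_L|^2_{\om'_j}\,\om_j'^n\leq C/L ,
\end{equation}
with $C$ independent of $L$.

\subsection{Overlapping limit components}
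Two limit components $U,U'$ are \emph{disjoint} if, for all compact sets $K\subset U$ and $K'\subset U'$, we have $\iota_j(K)\cap\iota'_j(K')=\emptyset$ for large $j$.

\begin{lem}\label{overlap}
If $U$ and $U'$ are not disjoint, then the following holds along a subsequence. For each compact $K'\subset U'$ and each $\eps>0$, there is a compact $K\subset U$ with $\Vol_{\om_j}(\iota'_j(K')\setminus\iota_j(K))\leq\eps$ for large $j$.
\end{lem}

\begin{proof}
Along a subsequence, the images of two fixed compact sets meet. By smooth convergence, an $\om_j$-ball of fixed radius about a common point lies in $\iota_j(K_1)\cap\iota_j'(K'_1)$, for slightly larger compact sets $K_1,K_1'$, and has volume at least $c>0$.

Choose a connected smooth domain $W\Subset U'$ containing $K'\cup K_1'$. For large $L$, the function $f=(1-\eta_L)\circ\iota'_j$ vanishes on a subset of $W$ of volume at least $c$. The Poincar\'e inequality on $W$ and \eqref{capacity} give $\int_Wf^2\,\iota_j'^*\om_j^n\leq C/L$ for large $j$. Take $K=\supp\eta_L$ with $L$ large.
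\end{proof}

\subsection{Two local results}
The first is the interior estimate of Chen--Cheng. We write $\BB_r\subset\mathbb C^n$ for the ball of radius $r$.

\begin{thm}[{\cite[Proposition 6.1]{CC1} and elliptic regularity}]\label{local}
There is $p_n>1$ with the following property. Let $\om$ be a smooth cscK metric on $\BB_1$, and let $\om_E$ be the Euclidean metric. Assume that $|S(\om)|$ and the $L^{p_n}(dV)$-norms of $\tr_{\om_E}\om$ and $\tr_\om\om_E$ are at most $C$. Then on $\BB_{1/2}$ the metric $\om$ is uniformly equivalent to $\om_E$, and all its derivatives are bounded, in terms of $n$, $C$ and the order of the derivative.
\end{thm}

The second combines Skoda's integrability theorem and the coherence of multiplier ideals, see \cite{De}, with the semicontinuity theorem of Demailly--Koll\'ar \cite{DK}.

\begin{thm}\label{skoda}
Let $u_j\to u$ in $L^1_{loc}$ be $\theta$-plurisubharmonic functions on a connected complex manifold, where $\theta$ is a fixed smooth closed form. Let $A>0$. The set $Z$ of points near which $e^{-2Au}$ is not integrable is a proper analytic subset, and $e^{-Au_j}$ is bounded in $L^1_{loc}$ outside $Z$ as $j\to\infty$.
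\end{thm}

\section{Approximation with Ricci curvature bounded below}\label{approx}

\subsection{The approximate metrics}
We use one step of the Ricci iteration \cite{Ru}, which is also the continuity equation of La Nave--Tian \cite{LT}. The volume inequality below is an elliptic counterpart of the familiar one along the K\"ahler--Ricci flow.

\begin{prop}\label{smoothing}
Let $(X,D,\om)$ be $\Lambda$-bounded and let $0<\tau\leq\Lambda^{-2}$. There is a smooth K\"ahler metric $\om^\tau\in[\om]+\tau K_X$ such that
\begin{gather}
\Ric(\om^\tau)\geq-\tau^{-1}\om^\tau,\qquad(\om^\tau)^n\leq e^{2\Lambda\tau}\om^n,\label{smooth1}\\
\int_X|(\om^\tau)^n-\om^n|\leq C\tau,\qquad\int_X|\om^\tau-\om|_\om\,\om^n\leq C\sqrt\tau .\label{smooth2}
\end{gather}
The constant $C$ depends only on $n$ and $\Lambda$.
\end{prop}

\begin{proof}
\textbf{Step 1: the equation.}
The class $[\om]+\tau K_X$ is K\"ahler. Write $\om=\om_0+dd^c\vphi$ with $\om_0$ smooth. By Richberg's theorem, there is a smooth K\"ahler form $\tilde\om=\om_0+dd^c\tilde\vphi$ with $|\tilde\vphi-\vphi|\leq\Lambda\tau^2/2$. Fix a volume form $\Omega$ and put $\theta=\om_0-\tau\Ric(\Omega)$. The Aubin--Yau theorem gives a K\"ahler form $\om^\tau=\theta+dd^cu$ with
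\[
(\om^\tau)^n=e^{(u-\tilde\vphi)/\tau}\Omega .
\]
Then $\tau\Ric(\om^\tau)=\tilde\om-\om^\tau$, which proves the Ricci bound.

\textbf{Step 2: the volume form.}
On $X\setminus D$, put $G=(u-\vphi)/\tau+\log(\Omega/\om^n)$. This function is bounded above and differs from $\log((\om^\tau)^n/\om^n)$ by at most $\Lambda\tau/2$. It satisfies
\[
\Delta_\om G=\tau^{-1}(\tr_\om\om^\tau-n)+S(\om).
\]
At a maximum point of $G+\eps\log|s_D|^2$, we obtain $\tr_\om\om^\tau\leq n+\Lambda\tau+C_\om\eps$. By the arithmetic-geometric mean inequality, $G\leq\frac32\Lambda\tau+C_\om\eps$ at that point. Letting $\eps\to0$ gives $G\leq\frac32\Lambda\tau$ everywhere. This proves \eqref{smooth1}.

\textbf{Step 3: the $L^1$-estimates.}
Let $\mu_1\leq\dots\leq\mu_n$ be the eigenvalues of $\om^\tau$ with respect to $\om$, and let $g$ be their geometric mean. For cohomological reasons,
\[
\int_X(g^n-1)\,\om^n\geq-C\tau,\qquad\int_X\Big(\sum_i\mu_i-n\Big)\om^n\leq C\tau .
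\]
Since $g^n\leq e^{2\Lambda\tau}$, we get $\int|g-1|\om^n\leq\int|g^n-1|\om^n\leq C\tau$. We also have
\[
(\sqrt{\mu_n}-\sqrt{\mu_1})^2\leq\sum_i\mu_i-ng,\qquad|\mu_i-g|\leq2\sqrt{\mu_n}\,(\sqrt{\mu_n}-\sqrt{\mu_1}).
\]
The Cauchy--Schwarz inequality now gives $\int|\mu_i-g|\om^n\leq C\sqrt\tau$, and \eqref{smooth2} follows.
\end{proof}

\begin{defn}
A \emph{comparison sequence} for a bounded sequence $(X_j,D_j,\om_j)$ is a sequence of smooth K\"ahler metrics $\om'_j$ on $X_j$ such that, for a fixed $\Gamma$,
\[
\Ric(\om_j')\geq-\Gamma\om_j',\qquad\om_j'^n\leq\Gamma\om_j^n,\qquad[\om_j']\prec\Gamma H_j .
\]
We write $B'$ and $\Vol'$ for its balls and volumes.
\end{defn}

For each fixed $\tau$, the metrics $\om_j^\tau$ form a comparison sequence.

\subsection{Projections adapted to a non-collapsed ball}
The next construction is a simple form of the peak section method used in \cite{DS,LS}.

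\begin{prop}\label{projection}
Let $\om'_j$ be a comparison sequence, and assume that $\Vol'B'(x_j,1)\geq\kappa>0$. Along a subsequence, there are bounded projections $\Phi_j$, a fixed ball $O\subset\mathbb C^n$ and holomorphic open embeddings $g_j:O\to B'(x_j,2)$ such that
\begin{equation}\label{nondeg}
g_j^*\om_j'^n\geq C^{-1}dV,\qquad C^{-1}dV\leq g_j^*\Phi_j^*\om_{FS}^n\leq C\,dV .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: a holomorphic ball.}
We use the following part of \cite[Theorem 1.4]{LS}. For each $\eps>0$ there is $\delta>0$ with this property: if a K\"ahler ball $B(p,\delta^{-1})$ has $\Ric>-\delta$ and is $\delta$-close to the Euclidean ball in the Gromov--Hausdorff distance, then $B(p,1)$ has a holomorphic chart which is an $\eps$-Gromov--Hausdorff approximation to its image.

A subsequence of $(X_j,\om_j',x_j)$ has a non-collapsed pointed limit, in which points with Euclidean tangent cones are dense \cite{ChCo}. Hence the quoted theorem applies, at a fixed small scale, to a ball contained in $B'(x_j,2)$. The image of a slightly smaller ball contains a Euclidean ball of fixed radius. The coordinate functions have bounded gradient there, by the Cheng--Yau estimate \cite{CY}. Inverting and rescaling the charts, we obtain holomorphic open embeddings $g_j:\BB_1\to B'(x_j,2)$ with
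\begin{equation}\label{lip}
g_j^*\om'_j\geq c\,dd^c|z|^2 .
\end{equation}
We identify $\BB_1$ with its image.

\textbf{Step 2: the weight.}
Let $\xi$ be a cutoff function supported in $\BB_{1/2}$ and equal to $1$ on $\BB_{1/3}$. For $y\in\BB_{1/4}$, put $\psi_y=(n+1)\xi\log|z-y|^2$. Then $\psi_y\leq0$ and $dd^c\psi_y\geq-C_ndd^c|z|^2$.

For any integer $m\geq1$, the class $mH_j$ contains a K\"ahler form $\Theta_j\geq(m/\Gamma)\om_j'$. By \eqref{lip}, we can fix $m\geq n+2$, independently of $j$ and $y$, so that
\[
\Theta_j+dd^c\psi_y\geq\tfrac12\Theta_j\ \text{ on }X_j,\qquad\tfrac12\Theta_j\geq dd^c|z|^2\ \text{ on }\BB_1 .
\]
The Euclidean mass of $\Theta_j$ on $\BB_1$ is bounded, by \eqref{lip} and the bound on $H_j\cdot[\om'_j]^{n-1}$. So on $\BB_{3/4}$ we can write $\Theta_j=dd^cu_j$, where $u_j\leq0$ is bounded in $L^1$. Equip $mH_j$ with a metric of curvature $\Theta_j$, and choose a holomorphic frame $e_j$ over $\BB_{3/4}$ with $|e_j|^2=e^{-u_j}$.

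Pass to a subsequence along which $u_j$ converges in $L^1_{loc}$. By Theorem \ref{skoda}, there is a ball $O'\subset\BB_{1/4}$ with $\int_{O'}e^{-u_j}dV\leq C$. Let $y$ be its centre.

\textbf{Step 3: the sections.}
Let $\xi'$ be a cutoff function supported in $O'$ and equal to $1$ near $y$. Put $\ell_0=1$ and $\ell_i=z_i-y_i$ for $1\leq i\leq n$. H\"ormander's estimate \cite{De} gives solutions of
\[
\bar\partial v_i=\bar\partial(\xi'\ell_i\,dz\otimes e_j),\qquad\int_{X_j}|v_i|^2e^{-\psi_y}\leq C ,
\]
where $dz=dz_1\wedge\dots\wedge dz_n$. The pole of $\psi_y$ forces $v_i$ to vanish to second order at $y$. Thus $\sigma_i=\xi'\ell_i\,dz\otimes e_j-v_i$ is a holomorphic section of $M_j=K_{X_j}+mH_j$. In the frame $dz\otimes e_j$, it has the same $1$-jet at $y$ as $\ell_i$. It is bounded in $L^2(\BB_{1/2})$, because $u_j+\psi_y\leq0$.

Since $m\geq n+2$, the bundle $M_j$ is ample and globally generated. Also $M_j\prec(m+\Lambda)H_j$. After an arbitrarily small generic perturbation, the $\sigma_i$ have no common zero, and $\Phi_j=[\sigma_0:\dots:\sigma_n]$ are bounded projections. By Cauchy's estimates, on a fixed small ball $O$ about $y$ the map $(\sigma_i/\sigma_0)_{i\geq1}$ is bounded and its differential is within $\frac12$ of the identity. This proves \eqref{nondeg}.
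\end{proof}

\section{Construction of limit components}\label{construction}

In this section we use Theorem \ref{apriori}, whose proof is postponed to Section \ref{estimates}.

\begin{thm}[Propagation theorem]\label{propagation}
Let $(X_j,D_j,\om_j)$ be a bounded sequence of cscK cone metrics. Let $\Phi_j$ be bounded projections, and put $\chi_j=\Phi_j^*\om_{FS}$. Assume that there are $\kappa>0$ and measurable sets $B_j\subset X_j$ with
\[
\Vol_{\chi_j}(B_j)\geq\kappa,\qquad\om_j^n\geq\kappa\chi_j^n\ \text{ on }B_j .
\]
Then a subsequence has a limit component $U$, with a compact set $K\subset U$ such that $\liminf_j\Vol_{\chi_j}(B_j\cap\iota_j(K))>0$.
\end{thm}

\begin{proof}
We pass to subsequences freely. Put $M_j=\Phi_j^*\mathcal O(1)$ and $F_j=\log(\om_j^n/\chi_j^n)$.

\textbf{Step 1: the limit covering.}
Let $R_j\in|K_{X_j}+(n+1)M_j|$ be the ramification divisor. The degrees of $\Phi_j$ and of $(\Phi_j)_*(R_j+D_j)$ are bounded. We may therefore assume that $\Phi_j$ has a fixed degree $d$, and that there are homogeneous polynomials $P_j$ of a fixed degree $k\geq1$ with
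\begin{equation}\label{divisor}
\operatorname{div}(\Phi_j^*P_j)\geq R_j+D_j,\qquad\sup_{\PP^n}|P_j|=1,\qquad P_j\to P\neq0 .
\end{equation}

Put $Y=\{P\neq0\}$ and $Y_t=\{|P|>t\}$. The function $|P|^2$ has finitely many critical values, so $Y_t\subset Y$ is a homotopy equivalence for small $t$. Choose $t_j\to0$ such that $P_j$ has no zero on $Y_{t_j}$. Over $Y_{t_j}$, the map $\Phi_j$ is an unramified covering of degree $d$.

The group $\pi_1(Y)$ is finitely generated, so $Y$ has only finitely many coverings of degree $d$. We may assume that all our coverings are restrictions of a single one, $\pi:\hat U\to Y$. It is algebraic by the Riemann existence theorem. We obtain holomorphic embeddings
\[
\iota_j:\pi^{-1}(Y_{t_j})\to X_j\setminus D_j,\qquad\Phi_j\circ\iota_j=\pi,
\]
with image $\Phi_j^{-1}(Y_{t_j})$. Write $\chi=\pi^*\om_{FS}$.

\textbf{Step 2: shrinking $B_j$.}
Write
\[
(\Phi_j)_*\om_j=m_j\om_{FS}+dd^cu_j',\qquad\sup u'_j=0 .
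\]
The numbers $m_j=[\om_j]\cdot M_j^{n-1}$ are bounded, so $u'_j$ is bounded in $L^1(\PP^n)$. If $\Gamma$ is large and $t$ is small, the three sets
\[
\{F_j>\Gamma\},\qquad\{u'_j\circ\Phi_j<-\Gamma\},\qquad X_j\setminus\Phi_j^{-1}(Y_t)
\]
have total $\chi_j$-volume less than $\kappa/2$. For the first set, this follows from $\int e^{F_j}\chi_j^n\leq C$.

The cover $\hat U$ has at most $d$ connected components. We replace $\hat U$ by one of them, and $B_j$ by a compact subset, and we increase $\Gamma$. We may then assume that
\begin{equation}\label{goodB}
B_j\subset\iota_j(K_0),\quad\Vol_{\chi_j}(B_j)\geq\frac{\kappa}{4d},\quad|F_j|\leq\Gamma\ \text{ and }\ u_j'\circ\Phi_j\geq-\Gamma\ \text{ on }B_j,
\end{equation}
where $K_0\subset\hat U$ is a fixed compact set. In particular, $\Vol_{\om_j}(B_j)$ is bounded below.

\textbf{Step 3: the weighted estimate.}
Let $\Sigma_j=\Phi_j^{-1}\{P_j=0\}$ and $h_j=\Phi_j^*\log|P_j|^2$. We check the hypotheses (A1) and (A2) of Section \ref{estimates}. Outside $\Sigma_j$, the metric $\chi_j$ is locally isometric to $\om_{FS}$, so (A1) holds.

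Choose a fixed $c>0$ with $2cM_j\prec[\om_j]$. There is a continuous function $\rho'_j$ on $X_j$, smooth outside $D_j$, with $\om_j+dd^c\rho'_j\geq2c\chi_j$. Put $\rho_j=\rho'_j+(c/k)h_j$. Then $\om_j+dd^c\rho_j\geq c\chi_j$, and $\rho_j\to-\infty$ along $\Sigma_j$. By \eqref{cone} and \eqref{divisor}, we have $-C_j\leq F_j\leq C_j-h_j$. Hence $|F_j|\leq-(2k/c)\rho_j$ near $\Sigma_j$. So (A2) holds with a constant independent of $j$.

Theorem \ref{apriori} gives functions $b_j\leq0$, smooth outside $\Sigma_j$, with $\max_{B_j}b_j\geq-1$, $\om_j+dd^cb_j\geq0$ and
\begin{equation}\label{weighted}
\int_{X_j}e^{Ab_j}(\tr_{\chi_j}\om_j+\tr_{\om_j}\chi_j)^{2p_n}\chi_j^n\leq C .
\end{equation}
Here $A$ and $C$ are independent of $j$.

\textbf{Step 4: a lower bound for the barrier.}
Since $b_j$ is bounded above, $\hat\om_j=\om_j+dd^cb_j$ extends across $\Sigma_j$ as a closed positive current in $[\om_j]$. Write
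\[
(\Phi_j)_*\hat\om_j=m_j\om_{FS}+dd^cu_j,\qquad\sup u_j=0,
\]
and assume that $u_j\to u$ in $L^1(\PP^n)$.

We now pull everything back to $\hat U$ by $\iota_j$ or $\pi$, without changing notation. A push-forward is a sum over the sheets of the covering, and so it dominates each sheet:
\[
\om_j\leq m_j\chi+dd^cu_j',\qquad\hat\om_j\leq m_j\chi+dd^cu_j .
\]
As $dd^cb_j=\hat\om_j-\om_j$, both $b_j+u_j'$ and $u_j-b_j$ are $m_j\chi$-plurisubharmonic.

The first of these functions is non-positive. By \eqref{goodB}, it is at least $-\Gamma-1$ at some point of $K_0$. Since $\hat U$ is connected, it is bounded in $L^1_{loc}(\hat U)$. It follows that $b_j$, and then $u_j-b_j$, is bounded in $L^1_{loc}(\hat U)$. The sub-mean value inequality for $u_j-b_j$ gives
\begin{equation}\label{blower}
b_j\geq u_j-C_K\quad\text{on each compact set }K\subset\hat U .
\end{equation}

\textbf{Step 5: convergence.}
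By Theorem \ref{skoda}, $e^{-Au_j}$ is bounded in $L^1_{loc}(\PP^n\setminus Z)$ for a proper analytic set $Z$. By Chow's theorem, $Z$ lies in a hypersurface $\{P'=0\}$. Let $U\subset\hat U$ be the preimage of $\{PP'\neq0\}$. It is connected.

By \eqref{blower}, $e^{-Ab_j}$ is bounded in $L^1_{loc}(U)$. By \eqref{weighted} and the Cauchy--Schwarz inequality, $\tr_\chi\om_j$ and $\tr_{\om_j}\chi$ are bounded in $L^{p_n}_{loc}(U)$. Theorem \ref{local} gives a subsequence converging in $C^\infty_{loc}(U)$ to a cscK metric. Finally, choose a compact set $K\subset U$ with $\Vol_\chi(K_0\setminus K)<\kappa/(8d)$, and use \eqref{goodB}.
\end{proof}

\section{The thick-thin decomposition}\label{decomposition}

Let $(X_j,D_j,\om_j)$ be a bounded sequence of cscK cone metrics. We may assume that $\Vol_{\om_j}(X_j)\to V$.

\subsection{A maximal family of limit components}
Suppose that pairwise disjoint limit components $U_1,\dots,U_k$ have been chosen along a subsequence, where $k\geq0$. Consider all limit components of further subsequences which are disjoint from $U_1,\dots,U_k$. If there are none, we stop. Otherwise, let $v_k$ be the supremum of their volumes. We choose one of them, $U_{k+1}$, with volume at least $v_k/2$, and pass to its subsequence.

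If the process does not stop, we take the diagonal subsequence. Disjointness gives $\sum_a\Vol(U_a)\leq V$, so $v_k\to0$. In either case, the family has the following property.

\smallskip
\noindent$(*)$\quad\emph{No limit component of any further subsequence is disjoint from all the $U_a$.}
\smallskip

Fix an exhaustion of each $U_a$ by compact sets $K_a^1\Subset K_a^2\Subset\cdots$. Choose $k_j\to\infty$ so slowly that the sets $\iota_j^a(K_a^{k_j})$, $a\leq k_j$, are defined and pairwise disjoint, and have volumes within $k_j^{-2}$ of $\Vol(K_a^{k_j})$. Let $X_j^{\thick}$ be their union, and let $X_j^{\thin}$ be its complement. Then Theorem \ref{main}(1) holds.

\subsection{Non-collapsed points are thick}
For a comparison sequence $\om'_j$, put
\[
G_j(\kappa)=\{x\in X_j:\ \Vol'B'(x,1)\geq\kappa\}.
\]

\begin{prop}\label{thickballs}
For every comparison sequence and every $\kappa>0$,
\[
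\Vol'(G_j(\kappa)\cap X_j^{\thin})\to0 .
\]
\end{prop}

\begin{proof}
Take a maximal disjoint family of unit balls centred in $G_j(\kappa)$. Their number is bounded, and the doubled balls cover $G_j(\kappa)$. So if the proposition fails, then along a subsequence there are $x_j\in G_j(\kappa)$ and $\delta>0$ with
\begin{equation}\label{contra}
\Vol'(B'(x_j,2)\cap X_j^{\thin})\geq\delta .
\end{equation}

Apply Proposition \ref{projection}, and put $B_j=g_j(O)$. On $B_j$ we have
\begin{equation}\label{chain}
\chi_j^n\leq C\om_j'^n\leq C\Gamma\om_j^n ,
\end{equation}
and $\Vol_{\chi_j}(B_j)$ is bounded below. Theorem \ref{propagation} gives a limit component $U'$ of a subsequence, and a compact set $K'\subset U'$, with $\Vol_{\chi_j}(B_j\cap\iota'_j(K'))\geq c>0$.

By $(*)$, $U'$ is not disjoint from some $U_a$. By Lemma \ref{overlap} and \eqref{chain}, along a further subsequence there is a compact set $K\subset U_a$ with $\Vol_{\chi_j}(B_j\cap\iota^a_j(K))\geq c/2$. Hence
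\[
\Vol'(B'(x_j,2)\cap\iota_j^a(K))\geq c'>0 .
\]

Let $\eta_L$ be the cutoff functions of $U_a$. For large $L$, the function $1-\eta_L$ vanishes on $\iota^a_j(K)$. The lower Ricci bound gives a uniform Neumann--Poincar\'e inequality on $B'(x_j,2)$, see \cite{Bu}. Together with \eqref{capacity}, it yields
\[
\limsup_j\int_{B'(x_j,2)}(1-\eta_L)^2\,\om_j'^n\leq C/L .
\]
For fixed $L$ and large $j$, $\eta_L$ vanishes on $X_j^{\thin}$. This contradicts \eqref{contra} when $L$ is large.
\end{proof}

\subsection{Collapsing of the thin part}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove (2) and (3). Let $\om_j'=\om_j^\tau$ be given by Proposition \ref{smoothing}, with $\tau$ fixed.

By Proposition \ref{thickballs}, we can choose $\kappa_j\to0$ so slowly that the sets $E_j=G_j(\kappa_j)\cap X_j^{\thin}$ satisfy $\Vol'(E_j)\to0$. By \eqref{smooth2}, $\limsup\Vol_{\om_j}(E_j)\leq C\tau$. Unit balls centred in $X_j^{\thin}\setminus E_j$ have volume less than $\kappa_j$. Taking $\tau$ small proves (2).

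For (3), fix $\kappa>0$ and put
\[
W_j=(\Omega_j\setminus G_j(\kappa))\cap\{\om_j^n\leq2\om_j'^n\}.
\]
By \eqref{smooth2}, the set $\{\om_j^n>2\om_j'^n\}$ has $\om_j$-volume at most $C\tau$. So Proposition \ref{thickballs} gives
\[
\Vol_{\om_j}(\Omega_j\cap X_j^{\thin})\leq\Vol_{\om_j}(W_j)+C\tau+o(1).
\]
Take a maximal $\frac14$-separated set $\{y_i\}$ in $(X_j,\om'_j)$. Let $f_i$ be uniformly Lipschitz cutoff functions, equal to $1$ on $B'(y_i,\frac14)$ and supported in $B'(y_i,\frac12)$. By the Bishop--Gromov inequality their supports have bounded overlap. Therefore
\[
\sum_i\int_{X_j}(|df_i|^2_{\om_j}+f_i^2)\,\om_j^n\leq C_\tau\int_{X_j}(\tr_{\om_j}\om_j'+1)\,\om_j^n\leq C_\tau .
\]
Let $w_i=\Vol_{\om_j}(W_j\cap B'(y_i,\frac14))$. If this intersection is not empty, it lies in a unit ball centred outside $G_j(\kappa)$. Thus $w_i\leq2\kappa$. By \eqref{sobolev}, $\sum_iw_i^{1/q}\leq C_\tau$. Hence
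\[
\Vol_{\om_j}(W_j)\leq\sum_iw_i\leq C_\tau(2\kappa)^{1-1/q}.
\]
We let $j\to\infty$, then $\kappa\to0$, and finally $\tau\to0$.
\end{proof}

\subsection{Ample canonical bundle and small eigenvalues}

\begin{proof}[Proof of Theorem \ref{ample}]
Let $\om'_j\in c_1(K_{X_j})$ be the K\"ahler--Einstein metric. The function $G=\log(\om_j'^n/\om_j^n)$ is bounded above and satisfies $\Delta_{\om_j}G=\tr_{\om_j}\om_j'+S(\om_j)$. As in Yau's Schwarz lemma, we apply the maximum principle to $G+\eps\log|s_{D_j}|^2$ and let $\eps\to0$. This gives $S(\om_j)<0$ and
\begin{equation}\label{schwarz}
\om_j'^n\leq(|S(\om_j)|/n)^n\,\om_j^n .
\end{equation}
So $\om_j'$ is a comparison sequence.

By the main theorem of \cite{SSW}, every subsequence of $(X_j,\om'_j)$ has a further subsequence which converges, with finitely many base points, to a finite union of non-collapsed spaces without loss of volume. It follows that
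\[
\lim_{\kappa\to0}\limsup_j\Vol'(X_j\setminus G_j(\kappa))=0 .
\]
By Proposition \ref{thickballs}, $\Vol'(X_j^{\thin})\to0$. Now integrate \eqref{schwarz} over $X_j^{\thick}$. The resulting lower bound is positive, because $K_{X_j}^n\geq1$ and $|S(\om_j)|\leq\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eigen}]
If one of the first two assertions fails, there are $k$ components $U_1,\dots,U_k$ of total volume less than $V$. Let $f_a$ be the cutoff function $\eta_L$ of $U_a$, and put $f_0=1-\sum_{a=1}^kf_a$. Let $j\to\infty$ and then $L\to\infty$. The $L^2$ Gram matrix of $f_0,\dots,f_k$ tends to a positive diagonal matrix, while their Dirichlet energies tend to zero by \eqref{capacity}. Hence $\lambda_k(\om_j)\to0$, a contradiction. The last assertion follows from Theorem \ref{ample}.
\end{proof}

\section{A priori estimates}\label{estimates}

\subsection{Main estimates}
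In this section $X$ need not be projective, and $S(\om)$ need not be constant. Let $\om$ be a K\"ahler cone metric on $(X,D)$. Let $\Sigma\supset D$ be a proper analytic subset, and put $X^\circ=X\setminus\Sigma$. Let $\chi$ be a smooth closed semipositive form on $X$ which is K\"ahler on $X^\circ$, and define $F$ by \eqref{system}. We assume the following, for some $\Gamma\geq1$.
\begin{enumerate}
\item[(A1)] The volume of $\om$ and $|S(\om)|$ are at most $\Gamma$. The bisectional curvature of $\chi$ on $X^\circ$ lies between $-\Gamma$ and $\Gamma$.
\item[(A2)] There is $\rho\in C^\infty(X^\circ)$, with compact superlevel sets, such that $\om+dd^c\rho\geq\Gamma^{-1}\chi$ on $X^\circ$, and $|F|\leq-\Gamma\rho$ outside some compact subset of $X^\circ$.
\end{enumerate}
The estimates do not depend on the size of $\rho$, nor on the compact set in (A2).

\begin{thm}\label{apriori}
Assume {\rm(A1)} and {\rm(A2)}. Let $B\subset X^\circ$ be a compact set with $B\neq X$ and $\Vol_\om(B)\geq\Gamma^{-1}$. There are constants $\delta,A>0$, depending only on $n$ and $\Gamma$, and a function $b\in C^\infty(X^\circ)$, such that
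\begin{gather}
b\leq0,\qquad\max_Bb\geq-1,\qquad\om+dd^cb\geq\delta\chi,\label{b1}\\
\min_BF+Ab\leq F\leq\max_BF-Ab .\label{b2}
\end{gather}
If moreover $|F|\leq\Gamma$ on $B$, then for every $p\geq1$,
\begin{equation}\label{b3}
\int_{X^\circ}e^{A_pb}(\tr_\chi\om+\tr_\om\chi)^p\,\chi^n\leq C_p ,
\end{equation}
where $A_p$ and $C_p$ depend only on $n$, $\Gamma$ and $p$.
\end{thm}

We write $\Delta=\Delta_\om$. By \eqref{system} and (A1),
\begin{equation}\label{lapF}
|\Delta F|\leq n\Gamma(1+\tr_\om\chi).
\end{equation}

\subsection{Estimate of the volume ratio}

\begin{proof}[Proof of \eqref{b1} and \eqref{b2}]
\textbf{Step 1: auxiliary function.}
Let $V=\Vol_\om(X)$. By \eqref{cone} and Ko\l odziej's theorem \cite{Ko1}, there is a continuous $\om$-plurisubharmonic function $w$ with
\[
(\om+dd^cw)^n=c\,\mathbf 1_{X\setminus B}\,\om^n,\qquad c=\frac{V}{V-\Vol_\om(B)} .
\]
Here $c^{1/n}\geq(1-\Gamma^{-2})^{-1/n}\geq1+\frac1{n\Gamma^2}$.

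Approximate the right hand side in $L^r$ by smooth positive volume forms of mass $V$. Yau's theorem \cite{Yau} gives solutions $w_i$ such that $\om+dd^cw_i$ is a smooth K\"ahler form. Suitably normalized, they converge uniformly to $w$, by \cite{Ko2}. We apply the arithmetic-geometric mean inequality to $\om+dd^cw_i$ and pass to the limit. In the sense of distributions, this gives
\[
\Delta w\geq n(c^{1/n}-1)\geq\Gamma^{-2}\quad\text{on }X^\circ\setminus B .
\]

\textbf{Step 2: the barrier.}
Put $s=\frac1{4n\Gamma^2}$ and $\delta=s/\Gamma$. Define
\[
b_0=(1-s)w+s\rho+\text{const},\qquad\max_Bb_0=0 .
\]
On $X^\circ\setminus B$, we have
\begin{equation}\label{barrier}
\Delta b_0\geq(1-s)\Gamma^{-2}-sn+\delta\tr_\om\chi\geq\delta(1+\tr_\om\chi).
\end{equation}

\textbf{Step 3: maximum principle.}
Put $A=2n\Gamma/\delta$. By \eqref{lapF} and \eqref{barrier}, the three continuous functions $b_0$, $F+Ab_0$ and $-F+Ab_0$ are strictly subharmonic on $X^\circ\setminus B$. Since $As\geq2\Gamma$, (A2) shows that they tend to $-\infty$ along $\Sigma$. Each of them therefore attains its maximum on $B$. This gives $b_0\leq0$ and \eqref{b2} for $b_0$.

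Finally, choose $i$ with $|w_i-w|\leq\frac12$, and put $b=b_0+(1-s)(w_i-w)-\frac12$. This function is smooth on $X^\circ$. It satisfies $b_0-1\leq b\leq b_0$ and $\om+dd^cb\geq\delta\chi$.
\end{proof}

\subsection{Weighted $W^{2,p}$-estimate}

\begin{proof}[Proof of \eqref{b3}]
We now have $|F|\leq\Gamma-Ab$. Put $t=\tr_\chi\om$. We use the elementary inequalities
\begin{equation}\label{elem}
t^{-1}\leq\tr_\om\chi\leq e^{-F}t^{n-1},\qquad t\leq e^F(\tr_\om\chi)^{n-1},\qquad|\cdot|_\chi^2\leq t\,|\cdot|^2_\om ,
\end{equation}
the last one for $1$-forms. Also $\Delta_\chi b\geq-t$, by \eqref{b1}.

\textbf{Step 1: differential inequality.}
The Aubin--Yau inequality and $\Ric(\om)=\Ric(\chi)-dd^cF$ give
\[
\Delta\log t\geq\frac{\Delta_\chi F}{t}-C_0\tr_\om\chi,\qquad C_0=C_0(n,\Gamma).
\]
Fix $N\geq A$ with $N\delta\geq n\Gamma+C_0+1$. Define
\[
v=e^{(p+1)(Nb-F)}\,t,\qquad Q=(p+1)Nb-pF .
\]
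Then $v=e^{Q-F}t$. By \eqref{b1} and \eqref{lapF},
\begin{equation}\label{diffineq}
\Delta\log v\geq(p+1)(\tr_\om\chi-C_1)+\frac{\Delta_\chi F}{t},\qquad C_1=n(\Gamma+N).
\end{equation}
Since $N\geq A$ and $b\leq0$, we have $Q\leq p\Gamma$. So \eqref{elem} gives
\begin{equation}\label{vbound}
v\leq e^{p\Gamma}(\tr_\om\chi)^{n-1}.
\end{equation}
In particular, by \eqref{cone}, both $\tr_\om\chi$ and $v$ are bounded on $X^\circ$, though not uniformly in $\om$.

\textbf{Step 2: integral inequality.}
Let $\eta\in C_c^\infty(X^\circ)$. Integration by parts gives
\begin{equation}\label{int1}
\int\eta^2v^p\,\Delta\log v\;\om^n\leq-\frac p2\int\eta^2v^p|d\log v|_\om^2\,\om^n+\frac2p\int v^p|d\eta|_\om^2\,\om^n .
\end{equation}
To treat the last term of \eqref{diffineq}, note that
\[
-\Delta_\chi F=\frac1p\big(\Delta_\chi Q-(p+1)N\Delta_\chi b\big)\leq\frac1p\Delta_\chi Q+2Nt,\qquad\frac{v^p}{t}\,\om^n=v^{p-1}e^Q\chi^n .
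\]
Put $\alpha=(p-1)\eta\,d\log v+2d\eta$. Integrating by parts with respect to $\chi$ and using \eqref{elem}, we obtain
\begin{align*}
\int\eta^2v^{p-1}e^Q\Delta_\chi Q\;\chi^n
&=-\int v^{p-1}e^Q\big(\eta^2|dQ|_\chi^2+\langle\eta\,dQ,\alpha\rangle_\chi\big)\chi^n\\
&\leq\frac14\int v^{p-1}e^Q|\alpha|_\chi^2\,\chi^n\leq\frac14\int v^p|\alpha|_\om^2\,\om^n .
\end{align*}
Consequently,
\begin{equation}\label{int2}
-\int\eta^2v^p\frac{\Delta_\chi F}{t}\,\om^n
\leq\int v^p\Big(2N\eta^2+\frac p2\eta^2|d\log v|_\om^2+\frac2p|d\eta|^2_\om\Big)\om^n .
\end{equation}
When \eqref{diffineq}, \eqref{int1} and \eqref{int2} are combined, the terms with $|d\log v|^2$ cancel, and we get
\[
(p+1)\int\eta^2v^p(\tr_\om\chi-C_1)\,\om^n\leq2N\int\eta^2v^p\om^n+\frac4p\int v^p|d\eta|^2_\om\,\om^n .
\]
Take $\eta=\zeta(\rho/L)$ and let $L\to\infty$. Since $v$ is bounded, the last integral tends to zero, by Lemma \ref{cutoff} with $\theta=\om'=\om$. Thus
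\begin{equation}\label{int3}
\int v^p\,\tr_\om\chi\;\om^n\leq C_2\int v^p\om^n,\qquad C_2=C_1+N .
\end{equation}

\textbf{Step 3: conclusion.}
By \eqref{int3}, the set $\{\tr_\om\chi\leq2C_2\}$ carries at least half of $\int v^p\om^n$. On this set, \eqref{vbound} bounds $v$ uniformly. Hence $\int v^p\om^n\leq C(n,\Gamma,p)$. Using $F\leq\Gamma-Ab$, we have
\[
v^p\om^n=e^{p(p+1)Nb-(p^2+p-1)F}\,t^p\chi^n\geq C^{-1}e^{p(p+1)(N+A)b}\,t^p\chi^n .
\]
This proves the estimate for $\tr_\chi\om$, for every $p$. The estimate for $\tr_\om\chi$ follows, since $\tr_\om\chi\leq e^{\Gamma-Ab}t^{n-1}$.
\end{proof}

\section{The endpoint of the cscK cone path}\label{path}

\begin{proof}[Proof of Theorem \ref{endpoint}]
Suppose that (i) fails. Along a subsequence, the sets $W_j=\{\vphi_j\geq-C_0\}$ then satisfy $\Vol_{\om_j}(W_j)\geq v$, for fixed $C_0$ and $v>0$.

\textbf{Step 1: reference data.}
Fix a K\"ahler form $\chi$, and put $F_j=\log(\om_j^n/\chi^n)$. Since $[\theta]$ is big, Demailly's regularization theorem \cite{De} gives $\rho_0\leq0$ with $\theta+dd^c\rho_0\geq3\eps\chi$ for some $\eps>0$. The function $\rho_0$ is smooth outside a proper analytic set $\Sigma_0$ and tends to $-\infty$ along it. Put $\Sigma=\Sigma_0\cup D$ and
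\[
\rho_j=\rho_0+\eps'\log|s_D|^2-\vphi_j .
\]
For a fixed small $\eps'>0$ and large $j$, we have $\om_j+dd^c\rho_j\geq\eps\chi$. By \eqref{cone}, $|F_j|\leq-(2/\eps')\rho_j$ near $\Sigma$. So (A1) and (A2) hold uniformly in $j$.

Let $B\subset W_j\setminus\Sigma$ be a compact set with $B\neq X$ and $\Vol_{\om_j}(B)\geq v/4$. Let $b$ be its barrier from Theorem \ref{apriori}. Then $\psi=\vphi_j+b$ extends to a $\theta_j$-plurisubharmonic function on $X$, and
\begin{equation}\label{psi}
\psi\leq b\leq0,\qquad\sup_X\psi\geq-C_0-1 .
\end{equation}
In particular, all such functions $\psi$ lie in a bounded subset of $L^1(X)$.

\textbf{Step 2: the volume ratio is bounded on a definite set.}
Let $m_j$ be a median of $F_j$ on $W_j$ with respect to $\om_j^n$. Choose $B$ as above inside $\{F_j\geq m_j\}$. By \eqref{b2} and \eqref{psi}, we have $F_j\geq m_j+A\psi$. Jensen's inequality gives
\[
\Vol_{\om_j}(X)=\int_Xe^{F_j}\chi^n\geq e^{m_j}\int_Xe^{A\psi}\chi^n\geq c\,e^{m_j}.
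\]
So $m_j$ is bounded above. On the other hand,
\[
\Vol_{\om_j}\{F_j<-\Gamma\}\leq e^{-\Gamma}\Vol_\chi(X).
\]
For a fixed large $\Gamma$, we can therefore choose $B=B_j$ as in Step 1 with $|F_j|\leq\Gamma$ on $B_j$.

\textbf{Step 3: convergence.}
Let $b_j$ and $\psi_j$ be the functions attached to $B_j$. Along a subsequence, $\psi_j$ and $\vphi_j$ converge in $L^1$. By Theorem \ref{skoda} and \eqref{psi}, $e^{-A_{2p_n}b_j}$ is bounded in $L^1_{loc}$ outside a proper analytic set $Z$. By \eqref{b3} and the Cauchy--Schwarz inequality, $\tr_\chi\om_j$ and $\tr_{\om_j}\chi$ are bounded in $L^{p_n}_{loc}(X\setminus(\Sigma\cup Z))$.

Theorem \ref{local} now shows that, locally on this set, $\om_j$ is uniformly equivalent to $\chi$ and bounded in every $C^k$. Since $\vphi_j$ converges in $L^1$ and $\Delta_\chi\vphi_j=\tr_\chi(\om_j-\theta_j)$, the potentials converge in $C^\infty_{loc}$. The limit defines a cscK metric, which proves (ii).
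\end{proof}

\end{document}
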